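\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\adeg}[1]{d_{\mathsf{alg}}(#1)}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lc}{lc}

\title{An optimal degree bound for planar functions\\ in odd dimension and large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

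\begin{abstract}
Let $n$ be odd and let the prime $p$ be large in terms of $n$. We prove that every planar function $F$ on $\F_{p^n}$ satisfies
\[
\adeg{G\circ F}\le 2\,\adeg{G}
\]
for all functions $G$ on $\F_{p^n}$, where $d_{\mathsf{alg}}$ is the algebraic degree. This is the best possible form of the bound $\adeg{G\circ F}\le\adeg{G}+n(p-1)/2$ of Beierle and Beyne. Equivalently, the Dembowski--Ostrom conjecture holds over these fields for arbitrary planar functions, with no assumption of monomial form or symmetry. For odd primes $n$, a complete classification follows. We also show that for every fixed $n$, even or odd, the number of planar functions on $\F_{p^n}$ is bounded by a polynomial in $p$.
\end{abstract}

\section{Introduction}
Let $p$ be an odd prime and $q=p^n$. A function $F\colon\F_q\to\F_q$ is \emph{planar} if $x\mapsto F(x+a)-F(x)$ is bijective for every $a\neq0$. Dembowski and Ostrom~\cite{DO} introduced these functions to describe projective planes with a large abelian collineation group. Two functions are \emph{equivalent} if they differ by affine permutations on both sides and the addition of an affine map, all over $\F_p$.

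Write $s_p(i)$ for the base-$p$ digit sum of $i$. The \emph{algebraic degree} $\adeg{F}$ of $F(x)=\sum_{i<q}a_ix^i$ is the maximum of $s_p(i)$ over all $i$ with $a_i\ne0$, and we put $\adeg{0}=0$. It is the total degree of $F$ as a polynomial map on $\F_p^n$. We call $F$ \emph{quadratic} if $\adeg{F}=2$. Up to affine terms, the quadratic functions are the Dembowski--Ostrom polynomials $\sum a_{ij}X^{p^i+p^j}$, and the planar ones among them describe the commutative semifields of odd order~\cite{CH}. The central problem on planar functions is whether there are any others.

\begin{conjecture}[Dembowski--Ostrom conjecture]\label{con:DO}
For $p>3$, every planar function on $\F_{p^n}$ is quadratic.
\end{conjecture}

The prime $3$ is excluded because of the monomials of Coulter and Matthews~\cite{CM}. The case $n=1$ was settled by Gluck~\cite{Gluck}, Hiramine~\cite{Hiramine}, and R\'onyai and Sz\H{o}nyi~\cite{RS}. For larger $n$, the published results known to us restrict the shape of $F$. Feng~\cite{Feng} treated homogeneous functions for $n=2$. Monomials were handled for $n=2,3,4$ in~\cite{Coulter,BCV,CL}, and polynomials whose ordinary degree is small compared with $q$ were studied in~\cite{Zieve,CSZ}. The closest result that applies to all planar functions is due to Beierle and Beyne, who used it to classify planar monomials when $n$ is a power of two and $p>5$.

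\begin{theorem}[\cite{BB}]\label{thm:BB}
Let $F$ be planar on $\F_q$. Then $\adeg{G\circ F}\le\adeg{G}+n(p-1)/2$ for every $G\colon\F_q\to\F_q$.
\end{theorem}

\paragraph{Our Results.}
Theorem~\ref{thm:BB} has content only for $\adeg{G}<n(p-1)/2$. We determine the optimal bound throughout this range, for odd $n$ and large $p$.

\begin{theorem}\label{thm:main}
For every odd $n$ there is a number $p_0(n)$ such that, for $p\ge p_0(n)$, every planar function $F$ on $\F_{p^n}$ is quadratic. Hence, for every $G\colon\F_q\to\F_q$,
\[
\adeg{G\circ F}\le2\,\adeg{G}.
\]
For each such $F$ and each $0\le j\le n(p-1)/2$, equality holds for some $G$ with $\adeg{G}=j$.
\end{theorem}

In particular, the bound on $\adeg{F}$ drops from $n(p-1)/2+1$ to $2$. For prime $n$ and large $p$, Menichetti's classification of division algebras~\cite{Menichetti} shows that quadratic planar functions are equivalent to quadratic monomials (see~\cite{BB,CH}). Together with Theorem~\ref{thm:main}, this gives a full list.

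\begin{corollary}
Let $n$ be an odd prime and $p$ large in terms of $n$. Then every planar function on $\F_{p^n}$ is equivalent to $x\mapsto x^{p^i+1}$ for some $0\le i\le(n-1)/2$.
\end{corollary}

The first half of the proof does not depend on the parity of $n$ and has the following consequence.

\begin{theorem}\label{thm:count}
For every $n$ there is a number $C(n)$ such that, for all odd primes $p$, there are at most $p^{C(n)}$ planar functions on $\F_{p^n}$.
\end{theorem}

\begin{remark}
We do not obtain explicit values of $p_0(n)$ and $C(n)$. Conjecture~\ref{con:DO} is not proved here for even $n$, nor for $p<p_0(n)$.
\end{remark}

Section~\ref{sec:secants} derives exact counting identities for the graph of $F$. Section~\ref{sec:alg} extends the Gauss sum argument behind Theorem~\ref{thm:BB} to show that the graph lies on an $n$-dimensional variety of bounded degree. Section~\ref{sec:def} shows that $F$ is given by a first-order formula of bounded length. We can then evaluate $F$ at Puiseux series, and Section~\ref{sec:growth} proves that it grows quadratically at infinity. Section~\ref{sec:main} rules out poles and branching, which leaves a polynomial of degree two.

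\section{Secants of the Graph}\label{sec:secants}
Let $F$ be planar. Identify $\F_q$ with $\F_p^n$ and let $D=\{(x,F(x))\}\subset\F_p^{2n}$. Vectors $(0,w)$ are called \emph{vertical}. Planarity says that every non-vertical vector equals $A-B$ for exactly one pair $A,B\in D$.

Let $\zeta$ be a primitive $p$-th root of unity, $\eta$ the quadratic character of $\F_p$, and $\mathfrak g=\sum_x\eta(x)\zeta^x$. For a linear form $\chi$, put $\widehat D(\chi)=\sum_{A\in D}\zeta^{\chi(A)}$, and define Fourier transforms of functions in the same way. If $\chi$ vanishes on all vertical vectors, then $\widehat D(\chi)$ is $q$ for $\chi=0$ and zero otherwise. For all other $\chi$, it is a Walsh coefficient of a bent function, so that by~\cite{KSW}
\begin{equation}\label{eq:walsh}
\widehat D(\chi)=\pm\,\mathfrak g^n\zeta^{a(\chi)}\qquad\text{for some }a(\chi)\in\F_p .
\end{equation}

In an expression $sA+tB$ we always assume $s+t=1$ and $st\ne0$. Let $R_s(P)$ be the number of pairs $(A,B)\in D^2$ with $sA+tB=P$, and put
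\[
E(P)=R_{1/2}(P)-1,\qquad M(P)=\sum_{A\in D}E(A+P).
\]

\begin{lemma}\label{lem:secants}
\begin{enumerate}[(a)]
\item $E$ is zero on $D$ and $\pm1$ elsewhere, and $R_s=1+\eta(st)^nE$.
\item $E(sA+tB)=\eta(st)^n$ for distinct $A,B\in D$. No three points of $D$ are collinear. If $\alpha\beta(\alpha+\beta)\neq0$, then $\alpha A+\beta B=P$ has at most two solutions in $D^2$.
\item $\sum_{A\in D}E(sA+tB)=\eta(st)^n\,(q\,1_D(B)-1)$ for every $B\in\F_p^{2n}$.
\item $M(\lambda P)=\eta(\lambda)^nM(P)$ for $\lambda\in\F_p^\times$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $A+B=A'+B'$ in $D$, then $A-A'=B'-B$, so $\{A,B\}=\{A',B'\}$. This gives the values of $E$. The automorphism $\zeta\mapsto\zeta^s$ maps $\widehat D(\chi)$ to $\widehat D(s\chi)$ and $\mathfrak g$ to $\eta(s)\mathfrak g$. For $\chi$ as in~\eqref{eq:walsh}, it follows that
\[
\widehat R_s(\chi)=\widehat D(s\chi)\widehat D(t\chi)=\eta(st)^n\mathfrak g^{2n}\zeta^{a(\chi)} .
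\]
The transform of $R_s-1$ vanishes at the remaining $\chi$. This proves (a), and (b) follows from it.

By (a), the sum in (c) equals $\eta(st)^n(T-q)$, where $T$ counts the solutions of $s(A-A')=t(B'-B)$ with $A,A',B'\in D$. Exactly one $B'$ makes $B'-B$ vertical, and it contributes $q\,1_D(B)$ solutions. Every other $B'$ contributes one. This proves (c).

Finally, $\widehat M(\chi)=\widehat E(\chi)\widehat D(-\chi)\in\{0,\pm\mathfrak g^{3n}\}$. Applying $\zeta\mapsto\zeta^\lambda$ gives $\widehat M(\lambda\chi)=\eta(\lambda)^n\widehat M(\chi)$, which is (d).
\end{proof}

\section{Equations of Bounded Degree}\label{sec:alg}
Put $N=2n$ and $m=n(p-1)/2$. In this section $p$ is large in terms of $n$, and $C$ denotes constants that depend only on $n$.

\begin{theorem}\label{thm:alg}
The graph $D$ is covered by at most $C$ absolutely irreducible subvarieties of $\Aff^{N}$ over $\F_p$. Each has dimension $n$ and degree at most $C$, and contains at least $q/C$ points of $D$.
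\end{theorem}

\subsection{Isolating a Point}
We begin with a lower bound for the dimension. The starting point is Stickelberger's theorem, as in~\cite{BB}. The pairing of tangent hyperplanes with the Frobenius map is inspired by the method of St\"ohr and Voloch~\cite{SV}.

\begin{lemma}\label{lem:isolate}
Let $h_1,\dots,h_c\in\F_p[x_1,\dots,x_N]$ have degree at most $d$ and vanish on $D$. Suppose that their differentials at $y_0\in D$ are independent, with common kernel $T$ of dimension $j=N-c$. If the Hessian at $y_0$ of some $\F_p$-linear combination $h$ of the $h_i$ is non-degenerate on $T$, then
\[
m\le j(p-1)/2+N(d+1).
\]
\end{lemma}
\begin{proof}
Normalize the valuation of $\QQ_p(\zeta)$ by $\ord p=p-1$, and write $[y]$ for the coordinatewise Teichm\"uller lift. By Stickelberger's theorem for $\F_p$, the function $y\mapsto[y]^i$ on $\F_p$, for $0\le i\le p-1$, is a combination of additive characters with coefficients of valuation at least $-i$. Also $\ord\widehat D(\chi)\ge m$ for all $\chi$. Since $[y]^p=[y]$, we obtain $\ord\sum_{y\in D}[y]^\alpha\ge m-\sum_ls_p(\alpha_l)$ for every multi-index $\alpha$. Legendre's formula $\ord(i!)=i-s_p(i)$ turns this into
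\begin{equation}\label{eq:moments}
\ord\sum_{y\in D}\frac{[y]^\alpha}{\alpha!}\ \ge\ m-|\alpha| .
\end{equation}

Let $b$ be the indicator polynomial of $y_0$, which has degree $N(p-1)$. Lift $b$, $h$ and the $h_i$ to $\ZZ_p$ without raising their degrees. With $a=j(p-1)/2$, define
\[
g_y(x)=h(x)+\sum_l\frac{\partial h}{\partial x_l}(x)\,([y_l]-x_l),\qquad
\Pi_y=b\,(h_1\cdots h_c)^{p-1}\,\frac{g_y^{\,a}}{a!}.
\]
Let $\mathcal A_y=\ZZ_p[x]/(x_l^p-[y_l]: 1\le l\le N)$. Let $\lambda_y$ be the functional on $\mathcal A_y\otimes\QQ_p$ that extracts the coefficient of $(x_1\cdots x_N)^{p-1}$. It sends $x^{p\beta}(x_1\cdots x_N)^{p-1}$ to $[y]^\beta$ and all other monomials to zero. We evaluate $\Sigma=\sum_{y\in D}\lambda_y(\Pi_y)$ in two ways.

The degree of $\Pi_y$ in $x$ is at most $N(p-1)(d+1)$. Expand $g_y^a/a!$ in the variables $[y_l]$. This writes $\Sigma$ as a $\ZZ_p$-linear combination of sums $\sum_y[y]^{\beta+\gamma}/(i!\,\gamma!)$ with $i+|\gamma|=a$ and $|\beta|\le N(d+1)$. By~\eqref{eq:moments},
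\[
\ord\Sigma\ge m-a-N(d+1).
\]

It remains to show that $\Sigma$ is a unit. Fix $y\in D$ and a basis $z_1,\dots,z_N$ of the $\ZZ_p$-linear forms in $x-[y]$. Then $\mathcal A_y/p=\F_p[z]/(z_1^p,\dots,z_N^p)$. Let $\mm$ be its maximal ideal. By Taylor's formula, $g_y$ is the sum of the constant $h([y])\in p\ZZ_p$ and of terms $\mu$ of degree at least two in $z$. Its quadratic part is $-1/2$ times the Hessian of $h$. Each term satisfies $\mu^i\in p^{2\lfloor i/p\rfloor}\mathcal A_y$, so $\mu^i/i!\in p\mathcal A_y$ for $i\ge p$. Also $h([y])^i/i!\in p\ZZ_p$ for $i\geq 1$. The multinomial theorem now shows that $g_y^a/a!\in\mathcal A_y$, and that modulo $p$ it is the sum of the products $\prod_\mu\mu^{i_\mu}/i_\mu!$ with $\sum i_\mu=a$ and all $i_\mu<p$.

Consequently $(h_1\cdots h_c)^{p-1}g_y^a/a!$ reduces into $\mm^{N(p-1)}$. This space is one-dimensional, it is annihilated by $\mm$, and $\lambda_y$ is non-zero on it. For $y\ne y_0$ we have $b\in\mm$, so $\lambda_y(\Pi_y)\equiv0\pmod p$.

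For $y=y_0$, choose $z_1,\dots,z_c$ to be the linear parts of the $h_i$. Choose the other $z_l$ so that the quadratic part of $g_y$ is $\sum_{l>c}\alpha_lz_l^2$ modulo $(p,z_1,\dots,z_c)$, with units $\alpha_l$. The only product that survives has exponent $(p-1)/2$ at each $\alpha_lz_l^2$. Thus $\Pi_{y_0}$ reduces to a non-zero multiple of $(z_1\cdots z_N)^{p-1}$, and $\Sigma$ is a unit.
\end{proof}

\subsection{A Maximal System of Equations}
Put $L=6N^2$ and $d_0=\lfloor p/L^{N+1}\rfloor$. For a polynomial $P$ over $\F_p$, let $D_P=\{y\in D:P(y)\ne0\}$. Fix $P_0$ of degree at most $d_0$ with $D_{P_0}\ne\emptyset$.

Let $c(d)$ be the largest number of polynomials of degree at most $d$ that vanish on $D$ and have independent differentials at some point of $D_{P_0}$. This function is non-decreasing with values in $\{0,\dots,N\}$. Hence there is a $d$ with
\[
d_0\le d\le p/L,\qquad c(d)=c(Ld)=:c .
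\]
Choose $h_1,\dots,h_c$ realizing $c(d)$, and a $c\times c$ minor $J$ of their Jacobian matrix with $D_{P_0J}\neq\emptyset$. The variety $U=\{h_1=\dots=h_c=0,\ J\ne0\}$ is smooth of pure dimension $j=N-c$. Its geometric components are disjoint, so those containing an $\F_p$-point are defined over $\F_p$.

Append a row $\chi$ to the Jacobian matrix, and let $e_1(y,\chi),\dots,e_j(y,\chi)$ be the minors of size $c+1$ that border $J$. The derivations $\partial_lu=e_l(y,\nabla u)$ span the tangent spaces of $U$ and raise degrees by at most $Nd$.

We use Frobenius roots, as in the theory of test ideals~\cite{BMS}. Let $Q$ be a power of $p$. Every polynomial $R$ over a perfect field of characteristic $p$ is uniquely a sum $\sum_\alpha R_\alpha^Qx^\alpha$ with $0\le\alpha_l<Q$. Its \emph{roots} $R_\alpha$ have degree at most $(\deg R)/Q$. They all vanish at $y$ if and only if $R\in\mm_y^{[Q]}$, the ideal generated by the $Q$-th powers of the elements of the maximal ideal of $y$. Part (b) below is an estimate of the type proved by Chardin and Philippon~\cite{CP}.

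\begin{lemma}\label{lem:dense}
Let $P$ be a multiple of $P_0J$ of degree at most $2N^2d$, and let $S=D_P$. Let $U_S$ be the union of the components of $U$ that meet $S$, and $\delta$ the degree of its closure.
\begin{enumerate}[(a)]
\item A polynomial of degree at most $2N^2d$ that vanishes on $S$ vanishes on $U_S$.
\item $\delta\binom{d+j}{j}\le|S|$. In particular, $|U_S(\F_p)|\le\delta p^j\le C|S|$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $u$ be a counterexample, which we may take over $\F_p$. Then $u|_U$ has finite order of vanishing at some points of $S$. Take $Q$ larger than all these finite orders, and let $\mathfrak n_y$ be the maximal ideal of the local ring of $U$ at $y$. Let $a$ be least such that $u^a\in\mathfrak n_y^{[Q]}$ for all $y\in S$. Then $2\le a\le Q$. Choose $y\in S$ with $u^{a-1}\notin\mathfrak n_y^{[Q]}$. At $y$, the order of $u^{a-1}|_U$ is at most $j(Q-1)$, so that of $u^a|_U$ is less than $(j+1)Q$.

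The roots of $R=(h_1\cdots h_c)^{Q-1}u^a$ vanish on $S$ and have degree at most $(N+2N^2)d$. Complete the $h_i$ to local coordinates $(h,z)$ at $y$. If all roots were in $(h)+(z)^{j+1}$, then $R$ would be in $(h_1^Q,\dots,h_c^Q)+(z)^{(j+1)Q}$. Taking the coefficient of $(h_1\cdots h_c)^{Q-1}$ would contradict the bound on the order of $u^a|_U$. Hence some root has order at most $j$ on $U$ at $y$.

As $j<p$, we can lower this order one step at a time by applying suitable $\partial_l$. We stop just before the result ceases to vanish on $S$. This produces $u'$ that vanishes on $S$ while some $\partial_lu'$ does not. Then $Pu'$ vanishes on $D$ and has degree at most $Ld$. At some point of $S$, its differential is independent of those of the $h_i$. This contradicts $c(Ld)=c$.

(b) Over $\overline\F_p$, choose a linear map $\pi\colon\Aff^N\to\Aff^j$ with a fiber that meets $U_S$ transversally in $\delta$ points $y_1,\dots,y_\delta$. On this fiber, the $h_i$ are local coordinates at each of these points. Let $b_l$ be any polynomial on the fiber that vanishes at all of them except $y_l$. For $Q>\deg b_l$, some root $f_l$ of $b_l(h_1\cdots h_c)^{Q-1}$ has the same property and has degree at most $cd$. Extend $f_l$ to $\Aff^N$ with the same degree.

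The points $y_i$ give $\delta$ formal sections of $\pi|_{U_S}$, and the matrix of values of the $f_l$ on these sections is invertible. Therefore the products of the $f_l$ with the monomials of degree at most $d$ in $\pi$ are linearly independent on $U_S$. By (a), they are linearly independent on $S$.
\end{proof}

The next proof rests on the classical fact that contact loci of general tangent hyperplanes are linear. We verify it directly, since we are in positive characteristic and $\delta$ is not yet bounded.

\begin{lemma}\label{lem:hessian}
The polynomials $h_1,\dots,h_c$ satisfy the hypotheses of Lemma~\ref{lem:isolate} at some point of $D_{P_0J}$.
\end{lemma}
\begin{proof}
The conormal bundle $\mathcal N=\{(y,\chi):y\in U,\ \chi=\sum\lambda_i\nabla h_i(y)\}$ is cut out transversally, where $J\ne0$, by the $N$ polynomials $h_i,e_l$. Let $K(y,\chi)$ be the kernel of their Jacobian matrix $\mathsf M$ with respect to $y$. It consists of the $\xi$ for which $(\xi,0)$ is tangent to $\mathcal N$. If $H$ is the Hessian of $\sum\lambda_ih_i$, then the tangent vectors of $\mathcal N$ are
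\[
(\dot y,\dot\chi)=\Big(\dot y,\ H\dot y+\sum\dot\lambda_i\nabla h_i\Big),\qquad \dot y\in T_yU .
\]
So $K$ is the radical of $H$ on $T_yU$. It is also the annihilator of the space of all $\dot\chi$.

Let $r$ be the minimum of $\dim K$ for $y\in D_{P_0J}$ and $\lambda\in\F_p^c$. Suppose that $r\ge1$. Choose a minor $\mu$ of $\mathsf M$ of size $N-r$ that is non-zero at such a point $(y_1,\lambda^{(1)})$. Apply Lemma~\ref{lem:dense} to
\[
P(y)=P_0(y)J(y)\,\mu\Big(y,\sum\lambda_i^{(1)}\nabla h_i(y)\Big).
\]
The larger minors of $\mathsf M$ have degree at most $N<p$ in $\lambda$. Their coefficients have degree at most $N^2d$ and vanish on $S$, hence on $U_S$. Thus $K$ has dimension $r$ on all of $\mathcal N^0=\{(y,\chi)\in\mathcal N:y\in U_S,\ \mu\ne0\}$.

By Cramer's rule, every vector of $K$ at a point of $\mathcal N^0$ extends to a section $\xi$ of $K$ whose $r$ coordinates outside the columns of $\mu$ are constant. Let $\partial$ be the vector field $(\xi,0)$, and let $\partial'$ be any local vector field on $\mathcal N^0$. Apply $\partial$ to $\langle\partial'\chi,\xi\rangle=0$. The vector $\partial\partial'\chi=[\partial,\partial']\chi$ is annihilated by $\xi$, so $\langle\partial'\chi,\partial\xi\rangle=0$. Hence $\partial\xi\in K$. Its $r$ distinguished coordinates vanish, and therefore $\partial\xi=0$.

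For $u\in\{h_i,e_l\}$, the $i$-th derivative of $u(y+\tau\xi,\chi)$ at $\tau=0$ is thus $\partial^iu=0$. As $u$ has degree less than $p$, it vanishes on the whole affine space $(y+K)\times\{\chi\}$. Consequently, if $y'\in y+K(y,\chi)$ and $(J\mu)(y',\chi)\ne0$, then $(y',\chi)\in\mathcal N^0$ and $K(y',\chi)=K(y,\chi)$.

Count such triples $(y,\chi,y')$ over $\F_p$ with $y\in S$. By the Schwartz--Zippel lemma, each $y$ allows at least $p^c/2$ values of $\chi$, and then at least $p^r/2$ values of $y'$. Conversely, $(y',\chi)$ allows at most $2p^{r-1}$ values of $y$, because $D$ has no three collinear points. Thus
\[
|S|\,p^{c+r}/4\le2\,|U_S(\F_p)|\,p^{c+r-1},
\]
which contradicts Lemma~\ref{lem:dense}(b) for large $p$. Hence $r=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Since $N(d+1)<(p-1)/2$, Lemmas~\ref{lem:isolate} and~\ref{lem:hessian} give $j\ge n$. For $S=D_{P_0J}$, Lemma~\ref{lem:dense}(b) gives $\delta p^j\le C|S|\le Cp^n$. Hence $j=n$ and $\delta\le C$, and some component of $U_S$ contains at least $q/C$ points of $D_{P_0}$.

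Start with $P_0=1$. As long as the closures of the components found so far miss a point of $D$, choose $P_0$ to vanish on them but not at that point, with degree at most the sum of their degrees. Every step covers $q/C$ new points. So there are at most $C$ steps, and $\deg P_0\le C^2\le d_0$ throughout.
\end{proof}

\section{Definability of Planar Functions}\label{sec:def}
Theorem~\ref{thm:alg} leaves open which points of these varieties belong to $D$. We now show that they are selected by a formula.

\subsection{Pseudo-Finite Fields}
Fix $n$, a sequence of primes tending to infinity, a planar function on $\F_p^n$ for each of them, and a non-principal ultrafilter. The ultraproduct $k$ of the fields $\F_p$ has characteristic zero. We keep the symbols $p,q,\eta,F,D,E,M$ for the corresponding ultraproducts, and $o(1)$ denotes an infinitesimal. A set or function is \emph{internal} if it is an ultraproduct. It is \emph{definable} if it is given by a first-order formula in the language of rings with parameters in $k$. We use the following results.

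\begin{enumerate}
\item[(F1)] An absolutely irreducible variety $Y$ of dimension $j$ over $k$ has $(1+o(1))p^j$ points~\cite{LW}. We write $\EE_Y$ for the standard part of the average over $Y(k)$.
\item[(F2)] For a definable family of sets $S_y$, there is a finite definable partition of the parameters such that $|S_y|=(\mu+o(1))p^j$ on each part, with constants $\mu>0$ and $j\geq 0$, unless $S_y$ is empty~\cite{CDM}.
\item[(F3)] Every definable set is the image of $Y(k)$ under a quasi-finite morphism from a possibly reducible variety $Y$~\cite{CDM}.
\item[(F4)] For every definable $S\subset Y(k)^2$, there is a finite definable partition of $Y(k)$ into sets $Y_a$, with constants $d_{ab}$, such that $|S\cap(I\times I')|=d_{ab}|I||I'|+o(|Y(k)|^2)$ for all internal $I\subset Y_a$ and $I'\subset Y_b$. This is Tao's algebraic regularity lemma~\cite{Tao}.
\end{enumerate}

By Theorem~\ref{thm:alg}, $D\subset X(k)$, where $X$ is a finite union of absolutely irreducible $n$-dimensional varieties that each contain a positive proportion of $D$. Let $X_1,X_2$ be two of these components, possibly equal. By Lemma~\ref{lem:secants}(b) and counting,
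\begin{equation}\label{eq:dominant}
X_1\times X_2\to\Aff^{2n},\quad(A,B)\mapsto\alpha A+\beta B\quad\text{is dominant if }\alpha\beta(\alpha+\beta)\ne0 .
\end{equation}
In particular, $T_AX_1$ and $T_BX_2$ are complementary for general $(A,B)$.

\subsection{An Iterated Cauchy--Schwarz Inequality}
Let $\Gamma$ be absolutely irreducible and let $\beta$ be a morphism on $\Gamma$. By the \emph{Stein factor} of $\beta$ we mean a map $\tilde\beta$ whose coordinates generate the algebraic closure of $k(\beta)$ in $k(\Gamma)$. After shrinking $\Gamma$, it is smooth with absolutely irreducible fibers, and $\beta$ factors through it.

\begin{lemma}\label{lem:chain}
Let $\alpha\colon\Gamma\to Y$ be a dominant morphism of absolutely irreducible varieties, and let $\beta$ be another morphism on $\Gamma$. There are an absolutely irreducible $\Gamma'$ and dominant morphisms $\alpha_0,\alpha_1\colon\Gamma'\to Y$ with the following properties.
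\begin{enumerate}[(a)]
\item For bounded internal real functions $H,H'$, if $\EE_{\Gamma'}H(\alpha_0)H(\alpha_1)=0$, then $\EE_\Gamma H(\alpha)H'(\beta)=0$.
\item At a general point $\gamma'\in\Gamma'$, the space $d\alpha_0(\ker d\alpha_1)$ contains $d\alpha(\ker d_\gamma\beta)$ for all $\gamma$ in a dense open subset of some component of $\alpha^{-1}(\alpha_0(\gamma'))$.
\end{enumerate}
\end{lemma}
\begin{proof}
Shrink $\Gamma$ as above for both $\alpha$ and $\beta$. Let $\Gamma_r$ be the variety of chains $(\gamma_0,\dots,\gamma_{2r})$ with $\tilde\beta(\gamma_{2i})=\tilde\beta(\gamma_{2i+1})$ and $\tilde\alpha(\gamma_{2i+1})=\tilde\alpha(\gamma_{2i+2})$. It is absolutely irreducible, being a tower of smooth fibrations with absolutely irreducible fibers. Put $\alpha_0=\alpha(\gamma_0)$ and $\alpha_1=\alpha(\gamma_{2r})$. The closures $\Sigma_r\subset Y^2$ of the images of $(\alpha_0,\alpha_1)$ are irreducible. They increase with $r$, since a chain may repeat points. Choose $r\geq1$ with $\Sigma_r=\Sigma_{r+1}$, and let $\Gamma'=\Gamma_r$.

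Let $\mathsf P_\alpha,\mathsf P_\beta$ be the orthogonal projections that average functions on $\Gamma(k)$ over the fibers of $\tilde\alpha,\tilde\beta$. The operator $\mathsf T=\mathsf P_\alpha\mathsf P_\beta\mathsf P_\alpha$ is positive semidefinite. For $|H|,|H'|\le1$, viewed as functions on $\Gamma(k)$, the inequalities of Cauchy--Schwarz and Jensen give
\[
\langle H,H'\rangle^{2r}\le\langle H,\mathsf TH\rangle^r\le\langle H,\mathsf T^rH\rangle .
\]
By (F1) applied to the fibers, the last term is $\EE_{\Gamma'}H(\alpha_0)H(\alpha_1)+o(1)$. This proves (a).

By generic smoothness, $d\alpha_0(\ker d\alpha_1)$ consists of the $\dot y$ such that $(\dot y,0)$ is tangent to $\Sigma_r$. If $\tilde\alpha(\gamma)=\tilde\alpha(\gamma_0)$ and $\tilde\beta(\gamma^*)=\tilde\beta(\gamma)$, then we can prepend $\gamma^*,\gamma$ to the chain. Hence $(\alpha(\gamma^*),\alpha_1)\in\Sigma_{r+1}=\Sigma_r$. Differentiating at $\gamma^*=\gamma$ proves (b).
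\end{proof}

\subsection{Proof of Definability}
\begin{proposition}\label{prop:def}
The set $D$ is definable.
\end{proposition}
\begin{proof}
We first prove this up to $o(q)$ points and then remove the error.

\paragraph{Approximate definability.}
Let $\Gamma$ be a sufficiently small dense open subset of $X_1\times X_2\times\Aff^1$, with coordinates $(A,B,u)$. Put $s=1/(1+u^2)$, so that $st$ is a square, and let $\beta=sA+tB$. Write $B-A=a+b$ with $a\in T_AX_1$ and $b=b(A,B)\in T_BX_2$. Then $\ker d\beta$ is spanned by $(a/s,\,b/t,\,\partial/\partial s)$.

The fiber product $\Gamma\times_{\tilde\beta}\Gamma$ is absolutely irreducible of dimension $2n+2$. By Cauchy--Schwarz, a positive proportion of its points $(A,B,u,A',B',u')$ have $A,B,A',B'\in D$. By~\eqref{eq:dominant}, $s\ne s'$ at a general point. For such points, $(B,B',u,u')$ determines $(A,A')$ up to two choices by Lemma~\ref{lem:secants}(b). Counting shows that
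\begin{equation}\label{eq:spread}
(B,B')\colon\ \Gamma\times_{\tilde\beta}\Gamma\to X_2\times X_2\quad\text{is dominant.}
\end{equation}

Apply Lemma~\ref{lem:chain} to $\alpha=(A,B)$ and $\beta$. We obtain $\Gamma'$ with maps $(A_0,B_0)$ and $(A_1,B_1)$. As $s$ varies, the vectors $(a/s,b/t)$ span a space containing $(0,b)$. So at a general point of $\Gamma'$ there is a tangent vector that fixes $A_0,A_1,B_1$ and moves $B_0$ by $b(A_0,B_0)$.

Apply the lemma again, now to the maps $B_0$ and $(A_0,A_1,B_1)$ on $\Gamma'$. We obtain $\Gamma''$ with two maps $\alpha_0,\alpha_1$ to $X_2$. Every component of a general fiber of $B_0$ dominates $X_1$. Hence $d\alpha_0(\ker d\alpha_1)$ contains $b(A,\alpha_0)$ for general $A\in X_1$.

We claim that $\Gamma''\to X_2\times X_2$ is dominant. Otherwise, the fibers of its image provide, through a general point of $X_2$, a proper subvariety $Y$ with $b(A,B)\in T_BY$ for general $(A,B)\in X_1\times Y$. The vector field spanning $\ker d\beta$ is then tangent to $X_1\times Y\times\Aff^1$. In characteristic zero, this makes its intersection with $\Gamma$ a union of fibers of $\tilde\beta$. Thus $B\in Y$ forces $B'\in Y$, contrary to~\eqref{eq:spread}.

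By (F2), the push-forward of the uniform measure of $\Gamma''$ to $X_2\times X_2$ has a density that takes finitely many values on definable sets. Apply (F4) to these sets, for every choice of $X_1$, and take a common refinement of the partitions of $X_2(k)$. Let $H$ be $1_D$ minus its average on each part. Then $\EE_{\Gamma''}H(\alpha_0)H(\alpha_1)=0$. Two applications of Lemma~\ref{lem:chain}(a) give
\[
\EE_{\Gamma'}\,1_D(A_0)H(B_0)1_D(A_1)H(B_1)=0,\qquad \EE_\Gamma\,1_D(A)H(B)E(sA+tB)=0 .
\]
Sum the second identity over $X_1$ and use Lemma~\ref{lem:secants}(c). This yields $\EE_{X_2}H1_D=0$, that is, $\EE_{X_2}H^2=0$. As $X_2$ was arbitrary, $D$ differs in $o(q)$ points from a definable set $D'\subset X(k)$.

\paragraph{Exact definability.}
Fix $s,s'\in k\setminus\{0,1\}$ with $s'\notin\{s,t\}$, and put $t'=1-s'$. For $B\in k^{2n}$, consider the triples $(A,A',A'')$ with
\[
sA+tB=s'A'+t'A''.
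\]
By Lemma~\ref{lem:secants}, the number of such triples in $D^3$ is $q\pm(q\,1_D(B)-1)$, with a fixed sign. Each coordinate determines a triple in $D^3$ up to two choices.

By~\eqref{eq:dominant}, there are a constant $C$ and a dense open $X'\subset X$ with the following property. For $B\in X'(k)$, all but $o(q)$ values of each coordinate occur in at most $C$ triples from $X(k)^3$. Count the triples in $D'^3$ whose three coordinates all have this property. The result differs by $o(q)$ from the count in $D^3$. By (F2), the set $D''=D\cap X'(k)$ is therefore definable.

Since $D''\subset D$ misses only $o(q)$ points, the counts in $D''^3$ and $D^3$ differ by $o(q)$ for every $B\in k^{2n}$. A second use of (F2) shows that $D$ is definable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Enumerate all formulas. Suppose that, for every $i$, some planar function in characteristic greater than $i$ has a graph that is not defined by any of the first $i$ formulas, for any choice of parameters. The ultraproduct of these functions contradicts Proposition~\ref{prop:def}. So finitely many formulas suffice for all large $p$, and each has a bounded number of parameters in $\F_p$. The remaining primes are absorbed into $C(n)$.
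\end{proof}

\section{Growth at Infinity for Odd $n$}\label{sec:growth}
From now on $n$ is odd, so $E(sA+tB)=\eta(st)$ on secants. This lets us treat $D$ much like the graph of a real convex function, with $\eta$ in the role of the sign.

\subsection{Puiseux Series}
Let $\K=\bigcup_lk((\varpi^{1/l}))$, with valuation $\nu$ and absolute value $|x|=2^{-\nu(x)}$. Vectors carry the maximum norm, and $\lc x$ denotes the leading coefficient vector. We call $x$ \emph{bounded} if $|x|\le1$. In that case $\bar x$ is its constant term. We write $x\equiv y$ for $|x-y|<1$.

The extension $\K/k$ is regular, and both fields have the same absolute Galois group. By the theory of pseudo-finite fields~\cite{Ax,CDM,FJ}, $\K$ is a relatively algebraically closed subfield of an elementary extension of $k$. Finite sets that are definable over $\K$ in this extension consist of $\K$-points. Hence $F$ and $E$ extend to $\K^n$ and $\K^{2n}$, and Lemma~\ref{lem:secants}(a) and (b) hold for the graph $D(\K)$, with $s\in\K$ and $\eta(s)=\eta(\lc s)$.

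By (F3), $D$ is the image of $Y(k)$ for a variety $Y$. Stratify $Y$ and discard the strata without $k$-points. We may then assume that $Y$ maps to $X$ and is a disjoint union of absolutely irreducible varieties that are quasi-finite over the domain $\Aff^n$ of $F$. The image of $Y(\K)$ is $D(\K)$. Let $V\subset\Aff^n$ be a dense open set over which $X$ is finite \'etale and $Y$ is \'etale. Points of $D$ over $V$ are called \emph{good}. All but $o(q)$ points are good. By Hensel's lemma, every point of $X(\K)$ that reduces to a good point lies in $D(\K)$, and
\begin{equation}\label{eq:continuous}
F(x)\equiv F(\bar x)\qquad\text{if $x$ is bounded and }\bar x\in V .
\end{equation}

We also need the structure of valuations on a curve. Let $Z$ be a smooth projective curve over $\K$, possibly disconnected, with a finite map $z\colon Z\to\PP^1$. Fix finitely many rational functions $f$ on $Z$, including $z$, and disregard each on the components where it vanishes identically. A \emph{place of level} $r\in\QQ$ is an extension $\xi$, to the function field of a component, of the Gauss valuation $\sum a_iz^i\mapsto\min(\nu(a_i)+ir)$. Its residue field is the function field of a smooth projective curve $C_\xi$ over $k$. Let $f_\xi$ be the residue of $\varpi^{-\xi(f)}f$. We call $\xi$ \emph{rational} if $C_\xi$ is absolutely irreducible.

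\begin{enumerate}
\item[(V1)] The places form a finite graph over the $r$-line. Each edge is parametrized by an interval of levels, and its interior places are either all rational or all non-rational. The functions $\xi\mapsto\xi(f)$ are continuous, and affine on edges. Inside a rational edge, $C_\xi$ is a projective line with a coordinate in which all $f_\xi$ are monomials.
\item[(V2)] The edges leaving $\xi$ towards higher (lower) levels correspond to the zeros (poles) $y$ of $z_\xi$ on $C_\xi$. Such an edge is rational if and only if $y$ is a $k$-point, and on it $\xi(f)$ has slope $\ord_yf_\xi/\ord_yz_\xi$. The rational edges with $r\to\infty$ correspond to the points $P\in Z(\K)$ with $z(P)=0$, and $\xi(f)$ tends to $\nu(f(P))$ along them.
\item[(V3)] For fixed $r$ and all but finitely many $a\in k$, the $\K$-points of $Z$ with $z=a\varpi^r$ correspond bijectively to the $k$-points $y$ with $z_\xi(y)=a$ on the curves $C_\xi$ of level $r$. At such a point, $f$ has leading term $f_\xi(y)\varpi^{\xi(f)}$.
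\end{enumerate}
Statements (V1) and (V2) are the simultaneous semistable reduction theorem and the slope formula~\cite{ABBR,BPR}, applied over the completed algebraic closure of $\K$ and taken modulo the Galois group. Statement (V3) is Hensel's lemma. By (V2), the endpoints of a rational edge are rational.

\subsection{Asymptotic Directions}
A \emph{good midpoint} is a point $(A+B)/2$ with distinct good $A,B\in D$. The next lemma is an analog of invariance of domain. Its proof uses that injective covers of curves are surjective on rational points, compare~\cite{GTZ}.

\begin{lemma}\label{lem:open}
If $Q$ is a good midpoint and $Q_1\in\K^{2n}$ satisfies $Q_1\equiv Q$, then $E(Q_1)=1$.
\end{lemma}
\begin{proof}
Write $Q=(A+B)/2$, and let $\mathcal U$ be the set of points of $X^2(\K)$ that reduce to $(A,B)$. Then $\mathcal U\subset D(\K)^2$. As $A\ne B$, the midpoint map $\pi$ is injective on $\mathcal U$. It suffices to show that $Q_1\in\pi(\mathcal U)$.

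By~\eqref{eq:dominant}, $\pi$ is \'etale at some $P_0\in\mathcal U$. Let $Q_0=\pi(P_0)$, and assume $Q_0\ne Q_1$. Let $Z$ be the smooth projective model of the component through $P_0$ of the preimage of the line $Q_0+z(Q_1-Q_0)$. Consider the functions $f=x_i-x_i(A,B)$, where $x_i$ runs over the coordinates of $X^2$. Call a place of level $r\geq0$ \emph{close} if it is rational and $\xi(f)>0$ for all these $f$.

First, let $\xi$ be close. By (V3) and the injectivity of $\pi$ on $\mathcal U$, the map $z_\xi\colon C_\xi(k)\to\PP^1(k)$ is injective outside a finite set. By (F1) and (F2), its image is cofinite. So every point of $\PP^1(\K)\setminus\PP^1(k)$ lifts to $C_\xi(\K)$, and reduction shows that $z_\xi$ is surjective on $k$-points. By (V2), rational edges leave $\xi$ in both directions. Their places of non-negative level near $\xi$ are close, by continuity.

Second, suppose that $\xi$ is a limit of close places along an edge, and let $y\in C_\xi(k)$ correspond to that edge. The coordinates have non-negative valuation at $\xi$. Their residues define a rational map $\rho\colon C_\xi\to\pi^{-1}(Q)$, and the slope formula gives $\rho(y)=(A,B)$. The $\K$-points of $C_\xi$ that reduce to $y$ are mapped into $\mathcal U\cap\pi^{-1}(Q)=\{(A,B)\}$. Thus $\rho$ is constant, which means that $\xi$ is close.

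The edge belonging to $P_0$ consists of close places for large $r$. By the two observations, we can continue through close places to level $0$. Replacing $z$ by $z-1$ does not change the places of level $0$. From there we continue to $r\to\infty$, and arrive at a point of $\mathcal U$ with $z=1$.
\end{proof}

\begin{proposition}\label{prop:cone}
There is a definable function $e\colon k^n\to\{0,\pm1\}$, vanishing only at $0$, with the following properties.
\begin{enumerate}[(a)]
\item $E(x,w)=e(w-F(x))$ and $e(\lambda w)=\eta(\lambda)e(w)$ for $\lambda\ne0$.
\item $e(w)=e(\lc w)$ for every non-zero $w\in\K^n$.
\item If $w\in k^n$ and $e(w)=1$, then $\varpi^2B\equiv(0,w)$ for some $B\in D(\K)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\sigma\in k\setminus\{0,1/2\}$ and $P\in k^{2n}$, with $(\sigma,P)\ne(1,0)$. At most two $A\in D$ have $\sigma A+P\in D$. For each $A'$ that is not good, the equation $\sigma A+P=(A'+A'')/2$ has at most two solutions $(A,A'')\in D^2$. Hence
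\begin{equation}\label{eq:robust}
\text{for all but $o(q)$ points $A\in D$, $\ \sigma A+P$ is a good midpoint or $E(\sigma A+P)=-1$.}
\end{equation}

\paragraph{Reductions of bounded points.}
Let $B\in D(\K)$ be bounded, and fix $s\in k$ with $\eta(st)=-1$. For $A\in D\setminus\{B\}$ we have $E(sA+tB)=-1$. By Lemma~\ref{lem:open}, $sA+t\bar B$ is not a good midpoint. So $\sum_AE(sA+t\bar B)=-q+o(q)$ by~\eqref{eq:robust}, and Lemma~\ref{lem:secants}(c) gives $\bar B\in D$.

\paragraph{Unbounded points.}
Call $g\in k^{2n}$ an \emph{asymptotic direction} if $g=\lc B$ for an unbounded $B\in D(\K)$. For $A\in D$, $\lambda\in k^\times$ and $t=\lambda\varpi^{-\nu(B)}$, we have
\begin{equation}\label{eq:asymptotic}
sA+tB\equiv A+\lambda g,\qquad E(sA+tB)=\eta(\lambda).
\end{equation}
For a non-square $\lambda$, Lemma~\ref{lem:open} and~\eqref{eq:robust} give $M(\lambda g)=-q+o(q)$. By Lemma~\ref{lem:secants}(d), $M(g)=q+o(q)$. So two proportional asymptotic directions differ by a square factor. It follows that leading terms cannot cancel in the following situation:
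\begin{equation}\label{eq:nocancel}
|sA+tB|=\max(|sA|,|tB|)\quad\text{if $A,B\in D(\K)$ are unbounded and }\eta(-st)=-1 .
\end{equation}

Put $\epsilon=-\eta(-1)$, so that the last condition reads $\eta(st)=\epsilon$. Let $Q\in\K^{2n}$ be bounded with $E(Q)=\epsilon$, and fix $s\in k$ with $\eta(st)=\epsilon$. By Lemma~\ref{lem:secants}(a), $Q=sA+tB$ with $A,B\in D(\K)$. Both are bounded by~\eqref{eq:nocancel}. Thus $\bar Q=s\bar A+t\bar B$ with $\bar A,\bar B\in D$, and $E(\bar Q)\in\{0,\epsilon\}$. Applying this to~\eqref{eq:asymptotic} gives
\[
E(A+\lambda g)\in\{0,\epsilon\}\qquad\text{for all $A\in D$ and all $\lambda$ with }\eta(\lambda)=\epsilon .
\]
If $g$ were not vertical, then $g=A'-A$ with $A,A'\in D$, and $E(A+\lambda g)=\eta(\lambda(1-\lambda))$. A value of $\lambda$ with $\eta(\lambda)=\epsilon$ and $\eta(1-\lambda)=-1$ would give a contradiction. Hence every asymptotic direction $g$ is vertical, and $E(A+\lambda g)=\epsilon$ for all $A\in D$ whenever $\eta(\lambda)=\epsilon$.

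\paragraph{Conclusion.}
Let $Q\in k^{2n}$ with $E(Q)=\epsilon$. Take $t=\lambda\varpi^2$ with $\lambda\in k$ and $\eta(\lambda)=\epsilon$, and write $Q=sA+tB$ with $A,B\in D(\K)$. By~\eqref{eq:nocancel}, $A$ is bounded. So $\bar A\in D$ and $\lambda\varpi^2B\equiv Q-\bar A\ne0$. Thus $Q=\bar A+\lambda g$ for an asymptotic direction $g\equiv\varpi^2B$.

This shows that the condition $E(x,F(x)+w)=\epsilon$ does not depend on $x$. Therefore $E(x,F(x)+w)=e(w)$ with $e(w)=M(0,w)/q$, and (a) follows from Lemma~\ref{lem:secants}(d). Taking $Q=(0,F(0)+\lambda w)$ gives (c).

If $w\in k^n$ and $e(w)=1$, then $A+(0,w)$ is a good midpoint for some $A\in D$, by~\eqref{eq:robust}. Lemma~\ref{lem:open} gives $e(w')=1$ for all $w'\equiv w$. Since (a) also holds over $\K$, scaling yields (b).
\end{proof}

\subsection{Quadratic Growth}
For $x,h\in\K^n$ with $|h|=1$, let $\phi(z)=F(x+zh)$. We write $\phi[a,b]$ and $\phi[a,b,c]$ for divided differences at distinct points. If $c=sa+tb$, then $s\phi(a)+t\phi(b)-\phi(c)=st(a-b)^2\phi[a,b,c]$. By Proposition~\ref{prop:cone}(a),
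\begin{equation}\label{eq:convex}
e(\phi[a,b,c])=1 .
\end{equation}
The next lemma is in the spirit of Carlitz's theorem on maps that preserve the quadratic character of differences~\cite{Carlitz}.

\begin{lemma}\label{lem:line}
The value $|\phi[a,b,c]|$ is the same for all distinct $a,b,c\in\K$.
\end{lemma}
\begin{proof}
Fix $c_0\in\K$, and put $\psi(z)=\phi[z,c_0]$ for $z\neq c_0$. Then $e(\psi(a)-\psi(b))=\eta(a-b)$. By the symmetry of divided differences, it suffices to show that $|\psi(a+z)-\psi(a)|/|z|$ is independent of $z$, for each $a$.

Say that $a$ \emph{separates} $b$ and $c$ if $\eta(a-b)=-\eta(a-c)$. By Proposition~\ref{prop:cone}(b), the leading terms of $\psi(a)-\psi(b)$ and $\psi(a)-\psi(c)$ then differ, so $|\psi(a)-\psi(b)|\le|\psi(b)-\psi(c)|$.

Now let $a$ be any point with $0<|a-b|\le|b-c|$. By Weil's bound for character sums, the smallest disc containing $b$ and $c$ contains a point $a'\neq c_0$, outside the residue classes of $a,b,c$, with prescribed values of $\eta(a'-a)$ and $\eta((a'-b)(a'-c))$. We choose it so that $a'$ separates $b$ and $c$, and $a$ separates $b$ and $a'$. Then
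\[
|\psi(a)-\psi(b)|\le|\psi(a')-\psi(b)|\le|\psi(b)-\psi(c)| .
\]
So $|\psi(b)-\psi(c)|$ is the diameter of the image of that disc. For fixed $a$, it follows that $\nu(\psi(a+z)-\psi(a))=\omega(\nu(z))$ for a non-decreasing function $\omega$.

Let $Z$ be the smooth projective model of the one-dimensional part of the pull-back of $Y$ to the line, with coordinate $z$ centered at $a$. Apply (V1)--(V3) to the coordinates $f$ of $\psi(a+z)-\psi(a)$. By (V3), there is a rational place at each level $r$, and every such place has $\min_f\xi(f)=\omega(r)$. Since rational edges have rational endpoints, $\omega$ is continuous and piecewise affine.

At all but finitely many levels, a rational place has $z_\xi=\gamma y^l$ with $l>0$, and the leading coefficient of $\psi(a+z)-\psi(a)$ is $wy^{l'}$. Here $\gamma\in k^\times$, $0\neq w\in k^n$, and $l'/l\ge0$ is the slope of $\omega$. Two points in different residue classes of a disc have images whose distance is the full diameter, so $l'\ne0$. For general $y,y'\in k$ we obtain
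\[
e(w)\,\eta(y^{l'}-y'^{\,l'})=\eta(\gamma)\,\eta(y^l-y'^{\,l}).
\]
By Weil's bound, $(y^{l'}-y'^{\,l'})(y^l-y'^{\,l})$ is a constant times a square as a polynomial in $y$. Both factors are squarefree, so $l'=l$. Thus $\omega$ has slope one everywhere, as required.
\end{proof}

\begin{proposition}\label{prop:growth}
We have $|F(x)|=|x|^2$ for all $x\in\K^n$ with $|x|>1$. There is a map $F_\infty\colon k^n\to k^n$ such that $\varpi^2F(x)\equiv F_\infty(h)$ whenever $\varpi x\equiv h$. Its image contains every $w$ with $e(w)=1$.
\end{proposition}
\begin{proof}
First take a line through a point of $V(k)$. Its reduction has all but finitely many points in $V$. For suitable $a,b,c\in k$, \eqref{eq:continuous} and~\eqref{eq:convex} show that $\phi(a)$ and $\phi[a,b]$ are bounded and that $|\phi[a,b,c]|=1$. Combine Lemma~\ref{lem:line} with Newton's formula
\[
\phi(z)=\phi(a)+(z-a)\phi[a,b]+(z-a)(z-b)\phi[a,b,z].
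\]
Every point lies on such a line, so $|F(x)|=|x|^2$ for $|x|>1$, and $|F(x)|\le1$ otherwise. Letting $|z|\to\infty$ in the same formula shows that $|\phi[a,b,c]|=1$ on every line.

Let $R=|\varpi^{-1}|$, and let $x$ and $x'=x+bh$ be distinct points of norm at most $R$, with $|h|=1$. For $c\ne b$ with $|c|=R$, the identity $\phi[0,b]=\phi[0,c]+(b-c)\phi[0,b,c]$ gives $|F(x)-F(x')|\le R\,|x-x'|$. Hence the reduction of $\varpi^2F(x)$ depends only on that of $\varpi x$, and $F_\infty$ is well defined.

If $e(w)=1$, Proposition~\ref{prop:cone}(c) provides $x$ with $\varpi^2F(x)\equiv w$. Then $|x|=R$, so $w$ is a value of $F_\infty$.
\end{proof}

\section{Proof of the Main Result}\label{sec:main}
Let $k_0\subset k$ be a countable, relatively algebraically closed subfield over which $Y$, $V$ and the components of $X$ are defined. A tuple is \emph{generic} over a field if its coordinates are algebraically independent over it. By countable saturation of ultraproducts, an internal set of positive density in $k^n$ contains points that are generic over any countable subfield.

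\subsection{Lifting Lines}
We will show that a pole of $F$ lets the family of divided differences degenerate to a line, much as in Mori's bend-and-break method. The following lemma forbids such lines.

\begin{lemma}\label{lem:lift}
Let $W\to\Aff^n$ be a finite surjective morphism over $k_0$, with $W$ normal and absolutely irreducible. Suppose that all but $o(q)$ points of $W(k)$ map into $\{e=1\}$. Let $\beta\ne0$ and $w$ be vectors over an algebraically closed field $\Omega\supset k_0$, with $w$ generic over $k_0(\beta)$. Then, for an indeterminate $\mu$ and $l\ge1$, the point $w-\mu^l\beta$ does not lift to $W(\Omega(\mu))$.
\end{lemma}
\begin{proof}
By purity, the branch locus is a hypersurface $\Delta=0$ over $k_0$, possibly empty. The preimage of the line $w+\Aff^1\beta$ is a geometric generic fiber of $W\to\Aff^n/\langle\beta\rangle$. It is therefore a disjoint union of smooth curves, which are conjugate and so have the same degree over the line.

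A lift would place the function field of one of these curves between $\Omega(\mu^l)$ and $\Omega(\mu)$. As $\Delta(w)\ne0$, this field is unramified at $\mu=0$, so it equals $\Omega(\mu^l)$. Then all the curves have degree one, and the line misses the branch locus. Hence the directional derivative $\partial_\beta\Delta$ is identically zero. This is a linear condition on $\beta$ over $k_0$, so it also holds for some non-zero $\beta'\in k_0^n$.

Over a line in direction $\beta'$ that is not contained in $\Delta=0$, the cover is finite \'etale, hence geometrically trivial. If one $k$-point of such a line lifts to $W(k)$, then all its $k$-points do. The image of $W(k)$ has positive density. So $e$ has average $1-o(1)$ on a positive proportion of the lines in direction $\beta'$.

On the other hand, Proposition~\ref{prop:cone}(a) gives $\widehat E=\widehat D\,\widehat e$ and $\widehat e(0)=0$. Thus $|\widehat e|=\sqrt q$ at all non-zero frequencies. By Parseval's identity, the averages of $e$ on the lines of a fixed direction have mean square at most $1/p$. This is a contradiction.
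\end{proof}

\subsection{Restriction to a Generic Line}
Call $h\in k^n$ \emph{admissible} if $F_\infty(h)$ is generic over $k_0$. The series $F(h/\varpi)$ is algebraic over $k_0(h,\varpi)$, so its coefficient $F_\infty(h)$ is algebraic over $k_0(h)$. For admissible $h$, the fields $k_0(h)$ and $k_0(F_\infty(h))$ therefore have the same algebraic closure. By Proposition~\ref{prop:growth}, there are admissible $h_1,\dots,h_n$ that are jointly generic over $k_0$. In particular, they form a basis of $k^n$.

\begin{lemma}\label{lem:generic}
Let $h$ be admissible and let $x\in k^n$ be generic over $k_0(h)$. There is a polynomial map $\theta$ of degree two such that $F(x+ch)=\theta(c)$ for $c=0$ and for all $c\in k$ generic over $k_0(x,h)$.
\end{lemma}
\begin{proof}
Let $w=F_\infty(h)$, and let $k_1$ be the algebraic closure of $k_0(x,h)$ in $k$. Let $\Omega$ be an algebraic closure of $k_1$. Put $\phi(z)=F(x+zh)$ and $a=\varpi^{-1}$, and fix $c\in k$ generic over $k_1$. Choose points $y_0,y_c\in Y(k)$ and $y_a\in Y(\K)$ over $x$, $x+ch$ and $x+ah$. Then $y_0$ is defined over $k_1$, and $y_a$ is defined over the field $\K_1$ of Puiseux series with coefficients in $k_1$. The field $L=k_1(c,y_c)$ is the function field of an absolutely irreducible curve over $k_1$. It is linearly disjoint from $\K_1$.

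The field $k_0(x,h,a,c,y_0,y_a,y_c)\subset\K$ is the function field of an absolutely irreducible variety $T$ over $k_0$. It contains the coordinates of
\begin{equation}\label{eq:Psi}
\Psi=\phi[0,a,c]=\frac{\varpi\,\phi[0,a]-\varpi\,\phi[0,c]}{1-c\varpi},\qquad\text{where }\varpi\,\phi[0,a]\equiv w .
\end{equation}
Since $\Psi\equiv w$ and $w$ is generic, $\Psi$ defines a dominant rational map $T\to\Aff^n$. Let $W$ be the normalization of $\Aff^n$ in the algebraic closure of $k_0(\Psi)$ in $k_0(T)$. By~\eqref{eq:convex}, $e(\Psi)=1$ at the $k$-points of a dense open subset of $T$. The general fiber of $T\to W$ is absolutely irreducible, so by (F1) the cover $W$ satisfies the hypothesis of Lemma~\ref{lem:lift}.

We claim that $\phi[0,c]$, regarded as a vector over $\Omega L$, has no pole at a point where $c$ takes a finite value $c_0$. Suppose otherwise. In a suitable local parameter $\tau$, we have $\phi[0,c]=\tau^{-l}(\beta+O(\tau))$, where $l\geq1$ and some coordinate of $\beta\in\Omega^n$ equals $1$. The substitution $\tau=\varpi^{1/l}/\mu$ makes $c$ transcendental over $\K_1$. It therefore embeds $\K_1L$ into the Puiseux series over $\Omega(\mu)$. By~\eqref{eq:Psi}, the image of $\Psi$ reduces to $w-\mu^l\beta$. As $W\to\Aff^n$ is finite, this point lifts to $W(\Omega(\mu))$.

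To contradict Lemma~\ref{lem:lift}, we check that $h$, and hence $w$, is generic over $k_0(\beta)$.

\paragraph{Case $c_0\ne0$.}
The point $(x+ch,\phi(c))$ is a generic point of a component of $X$, and $\phi(c)$ has a pole. So our valuation is non-trivial on the function field of that component. Its residue field $\kappa$ there has transcendence degree at most $n-1$ over $k_0$. It contains the coordinates of $x+c_0h$, and those of $\beta$, which are residues of ratios of coordinates of $\phi(c)$. The field $\kappa(h,c_0)$ contains $x$ and $h$, so it has transcendence degree at least $2n$. Hence $h$ is generic over $\kappa$.

\paragraph{Case $c_0=0$.}
Since $X$ is finite \'etale over $x$, we have $\phi(c)=w'+O(c)$ with $w'$ algebraic over $k_0(x)$. There is a pole exactly when $w'\ne F(x)$, and then $\beta$ is proportional to $w'-F(x)$. So $\beta$ is algebraic over $k_0(x)$, and $h$ is generic over $k_0(\beta)$.

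\medskip
This proves the claim. Now consider the curve in $X$ with generic point $(x+ch,\phi(c))$ over $\Omega$. By the claim, $\phi(c)$ has no pole at finite $c$, and every branch over $c=0$ passes through $(x,F(x))$. As $X\to\Aff^n$ is \'etale at this point, there is only one such branch, and it is unramified. So the curve has degree one over the line and is the graph of a polynomial map $\theta$ with $\theta(0)=F(x)$. It is the unique curve of $X$ through $(x,F(x))$ over this line, so $\theta$ does not depend on the choice of $c$.

The definable set of $z\in k$ with $\phi(z)\ne\theta(z)$ lies in the countable field $k_1$, so it is finite. Hence $\phi(\varpi^{-1})=\theta(\varpi^{-1})$, and Proposition~\ref{prop:growth} gives $\deg\theta=2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that non-quadratic planar functions on $\F_{p^n}$ exist for arbitrarily large $p$, and form their ultraproduct as above. Let $x$ be generic over $k_0(h_1,\dots,h_n)$. Then $B=(x,F(x))$ is a generic point of a component $X_1$ of $X$.

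Near $B$, the variety $X_1$ is the graph of an algebraic function $F_1$. By Lemma~\ref{lem:generic}, its third derivative at $B$ in direction $h_1$ vanishes. Since $h_1$ is generic over $k_0(B)$, all third partial derivatives of $F_1$ vanish at $B$, and hence identically. In characteristic zero, this means that $F_1$ is a polynomial map of degree at most two.

Let $c_1,\dots,c_n\in k$ be jointly generic over $k_0(x,h_1,\dots,h_n)$. Applying Lemma~\ref{lem:generic} successively in the directions $h_1,\dots,h_n$ shows that $F$ and $F_1$ agree at $x+\sum c_ih_i$. Thus they agree at every point that is generic over $k_0(x,h_1,\dots,h_n)$. Each component of $X$ contains a point of $D$ over such a point, so $X=X_1$. Since $D\subset X(k)$, we conclude that $F=F_1$ everywhere. Hence almost all functions in our sequence have algebraic degree at most two. Affine functions are not planar, so this is a contradiction.

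Thus $F$ is quadratic for $p\ge p_0(n)$, which gives $\adeg{G\circ F}\le2\,\adeg{G}$.

For sharpness, note that exactly $(q-1)^2$ pairs $(x,y)$ have $F(x)\ne F(y)$. Therefore $\sum_{x,y}(F(x)-F(y))^{q-1}=1$ in $\F_q$. Expanding the power, we find an exponent $b\le q-1$ with $s_p(b)\le n(p-1)/2$ and $\sum_xF(x)^b\ne0$. The latter means that $\adeg{F^b}=n(p-1)$, which forces $s_p(b)=n(p-1)/2$. Write $b=b'+b''$ without carries and with $s_p(b')=j$. Then $\adeg{F^{b'}}\ge n(p-1)-2s_p(b'')=2j$, so $G(x)=x^{b'}$ attains equality.
\end{proof}

\section{The Case of Even $n$}
Sections~\ref{sec:secants}--\ref{sec:def} hold for every $n$. Oddness is first used in Proposition~\ref{prop:cone}. For even $n$, the function $E$ equals $1$ at every point of a secant outside $D$. We then lose the sign changes that prevent cancellation in~\eqref{eq:nocancel} and that determine the slope in Lemma~\ref{lem:line}, and we do not know a replacement for them. By Proposition~\ref{prop:def}, however, counterexamples to Conjecture~\ref{con:DO} in a fixed even dimension and arbitrarily large characteristic would all be given by first-order formulas of bounded length.

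\end{document}
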